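\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title[The Benedetto--Ih conjecture]{On the Benedetto--Ih conjecture in prime degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a number field, and let $\alpha$ be an algebraic number such that $x^d+\alpha$ is not post-critically finite. Benedetto and Ih conjectured that only finitely many post-critically finite parameters of the family $x^d+c$ are $S$-integral relative to $\alpha$. They proved this when no conjugate of $\alpha$ lies on the boundary of the Multibrot set. We prove the conjecture for every $\alpha$ when $d$ is a prime whose ramification indices in $k$ are less than $d-1$. In particular, it holds over $\Q$ in every odd prime degree. For the other pairs $(d,k)$ with $d$ prime, we prove finiteness when the tail length or the period is bounded, and we deduce the full statement from Vojta's conjecture for plane curves.
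\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq 2$, and put $f_c(x)=x^d+c$. We write $f_c^j$ for the $j$th iterate of $f_c$, and $a_j(c)=f_c^j(0)$ for the points of the critical orbit. The parameter $c$ is \textbf{post-critically finite} (\textbf{PCF}) if this orbit is finite. Its \textbf{type} is then the pair $(m,n)$, where $m\geq 0$ and $n\geq 1$ are minimal with $a_{m+n}(c)=a_m(c)$. Either $m=0$, and $c$ is a \textbf{Gleason parameter}, or $m\geq 2$, and $c$ is a \textbf{Misiurewicz parameter}. A PCF parameter is an algebraic integer, and all of its conjugates lie in the \textbf{Multibrot set}
$$\M=\{c\in\C : \text{the sequence } a_j(c) \text{ is bounded}\}.$$

PCF parameters are dynamical analogues of torsion points and of singular moduli. Such special points are expected to be rarely integral with respect to a point that is not special. Baker, Ih and Rumely \cite{BIR} proved this for roots of unity and for torsion points of elliptic curves, and Habegger \cite{Hab} proved a finiteness theorem of the same kind for singular moduli.

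\begin{definition}
Let $k$ be a number field, and $S$ a finite set of places of $k$ containing the archimedean ones. A number $c\in\overline{k}$ is \textbf{$S$-integral relative to} $\alpha\in\overline{k}$ if, for every $v\notin S$ and all $k$-embeddings $\sigma,\tau:\overline{k}\to\C_v$, the points $\sigma(c)$ and $\tau(\alpha)$ lie in different residue classes of $\mathbb{P}^1(\C_v)$.
\end{definition}

\begin{conjecture}[Benedetto--Ih {\cite[Conjecture 1.2]{BI}}]\label{conj}
Let $k$ and $S$ be as above, and suppose that $\alpha\in\overline{k}$ is not PCF. Then only finitely many PCF parameters are $S$-integral relative to $\alpha$.
\end{conjecture}

Here is what is known. Benedetto and Ih \cite{BI} proved Conjecture \ref{conj} under the hypothesis that no complex conjugate of $\alpha$ over $\Q$ lies on $\partial\M$. Padhy and Rout \cite{PR} gave quantitative versions under the same hypothesis. The hypothesis keeps PCF parameters from accumulating at $\alpha$. Without it, a single conjugate of $c$ that is extremely close to $\alpha$ could outweigh all the others in the product formula, and equidistribution cannot detect this.

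Our main theorem puts no condition on $\alpha$.

\begin{theorem}\label{main}
Let $d=p$ be a prime, and let $k$ be a number field in which every prime above $p$ has ramification index less than $p-1$. Then Conjecture \ref{conj} holds over $k$, for every $S$ and every $\alpha\in\overline{k}$ that is not PCF.
\end{theorem}

\begin{corollary}\label{corQ}
Conjecture \ref{conj} holds over $\Q$ in every odd prime degree. Over any given number field, it holds in all but finitely many prime degrees.
\end{corollary}
\begin{proof}
Theorem \ref{main} applies to every odd prime that is unramified in $k$.
\end{proof}

Over $\Q$, the result can be phrased in terms of resultants.

\begin{corollary}\label{corRes}
Let $d$ be an odd prime, and let $A\in\Z[c]$ be a nonconstant irreducible polynomial whose roots are not PCF. As $H$ runs through the minimal polynomials of the PCF parameters, the largest prime factor of $\Res(A,H)$ tends to infinity.
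\end{corollary}
\begin{proof}
Let $S$ contain the primes dividing the leading coefficient of $A$. If all prime factors of $\Res(A,H)$ lie in $S$, then the roots of $H$ are $S$-integral relative to a root of $A$. By Corollary \ref{corQ}, this happens for only finitely many $H$.
\end{proof}

\begin{example}
Let $d=3$, choose $t$ with $3t^2=(3+4i)/5$, and put $\alpha=t-t^3$. Then $t$ is an irrationally indifferent fixed point of $f_\alpha$. Hence $\alpha$ is not PCF, it lies on $\partial\M$, and PCF parameters accumulate at it. The results of \cite{BI} and \cite{PR} do not apply to $\alpha$, while Corollaries \ref{corQ} and \ref{corRes} do.
\end{example}

To describe what we obtain for the remaining fields, and for $d=2$, we need the following special case of Vojta's conjecture \cite[Conjecture 3.4.3]{Vojta}. Here $m_S(C,\cdot)$ is the proximity function of $C$, and $h$ is the Weil height.
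\begin{itemize}
\item[(V)] For every number field $K$, finite set $S$ of places of $K$, and smooth curve $C\subset\mathbb{P}^2_K$, we have $m_S(C,P)\leq 4h(P)+O(1)$ for all $P\in\mathbb{P}^2(K)$ outside a proper Zariski closed subset.
\end{itemize}

\begin{theorem}\label{other}
Let $d$ be any prime, and let $k$, $S$ and $\alpha$ be as in Conjecture \ref{conj}.
\begin{itemize}
\item[(a)] For each $B$, only finitely many PCF parameters whose type satisfies $\min(m,n)\leq B$ are $S$-integral relative to $\alpha$. In particular, only finitely many Gleason parameters are.
\item[(b)] If \textup{(V)} holds, then Conjecture \ref{conj} holds in degree $d$.
\end{itemize}
\end{theorem}

\begin{remark}
Proofs of Vojta's conjecture were announced in 2026; see the references in \cite{Ann1,Ann2}. They would make part (b) unconditional. We have not verified them, and (V) is used nowhere else in this paper. We prove nothing about composite $d$.
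\end{remark}

The proofs need lower bounds for the degree of a PCF parameter. Goksel \cite{G1,G2} and Buff, Epstein and Koch \cite{BEK} used ramification above $d$ to study the Galois orbits of Misiurewicz parameters. For prime $d$, this gives degrees of the expected order $d^{m+n}$ as long as $n$ is bounded. We need bounds that are uniform in the period.

\begin{theorem}\label{mis}
Let $d=p$ be a prime, and let $c_0$ be a Misiurewicz parameter of type $(m,n)$.
\begin{itemize}
\item[(a)] We have $[\Q(c_0):\Q]\geq \delta p^{m+n}$, where $\delta>0$ depends only on $p$.
\item[(b)] Let $k$ be a number field, and $e$ the largest ramification index of $p$ in $k$. Then, as $\min(m,n)\to\infty$,
$$[k(c_0):k]\geq \Big(\frac{p-1}{e}-o(1)\Big)p^{m+n-2}.$$
\end{itemize}
\end{theorem}

\begin{theorem}\label{gle}
Let $d$ be a prime. If $n$ is large enough, every Gleason parameter $c_0$ of period $n$ satisfies $[\Q(c_0):\Q]\geq n^{3/2}$.
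\end{theorem}

The exponent in Theorem \ref{gle} is not optimal, but any exponent above $1$ would serve our purpose. Both theorems rest on Lemma \ref{branch}: a periodic point continues analytically over a $p$-adic disc of radius greater than $1$, and one such branch passes through many conjugates of the post-critical cycle.

Several of the tools are borrowed. Using ramification to place many conjugates in one residue class is the technique of \cite{G1,G2}. The determinant argument in Section 3 is a form of Bost's slope method \cite{Bost}, close to the holonomy bounds of Calegari, Dimitrov and Tang \cite{CDT}. Lemma \ref{energy} is an energy estimate in the style of Favre and Rivera-Letelier \cite{FRL}. The polynomials \eqref{basis} and the pigeonhole argument that ends Section 4 follow Baker \cite{Baker} and Benedetto \cite{Ben}. The use of the product formula in Section 2 is that of \cite{BIR,BI}.

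We close the introduction with notation. From here on $d=p$ is a prime, and implied constants may depend on $p$. Absolute values extend the usual ones on $\Q$, heights are absolute and logarithmic, and $\log^+x=\max(0,\log x)$. If $c$ has type $(m,n)$ and $j\in\Z/n\Z$, we put
$$x_j(c)=a_{j'}(c),\qquad z_j(c)=(x_j(c),c),$$
where $j'\geq m$ is any representative of $j$. For an integer $b=\sum b_ip^i\geq0$ written in base $p$, we put
\begin{equation}\label{basis}
T_b(x,c)=\prod_i f_c^i(x)^{b_i}\in\Z[x,c].
\end{equation}
This polynomial is monic of degree $b$ in $x$, and $T_b(c,c)$ is monic of degree $b$ in $c$.

For $c\in\M$, let $\mathcal{K}_c$ be the filled Julia set of $f_c$. The sets $\M$ and $\mathcal{K}_c$ are compact and connected, have connected complement and capacity $1$, and lie in the disc $|x|\leq 2$ (see \cite{BD,EMS}). Set $C_0=p\,3^{p-1}+1$. For $c\in\M$ and $x\in\mathcal{K}_c$, induction on $j$ gives
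\begin{equation}\label{lip}
|f_{c'}^j(x')-f_c^j(x)|\leq C_0^j\,\delta\qquad\text{if } |x'-x|,\ |c'-c|\leq\delta\leq C_0^{-j}.
\end{equation}

\section{Proof of Theorems \ref{main} and \ref{other}}

In this section we deduce the finiteness theorems from Theorems \ref{mis} and \ref{gle}. The proofs of those two theorems use only \eqref{holder} and Lemma \ref{energy} from this section. We begin with three known results. For a place $v$ and $\alpha\in\C_v$, put $G_v(\alpha)=\lim_j p^{-j}\log^+|f_\alpha^j(\alpha)|_v$.

\begin{theorem}[{\cite[Lemma 2.1 and Theorem 3.2]{BI}}]\label{BIlocal}
Let $v$ be a place of $k$, and let $\alpha\in\C_v$. If $v$ is archimedean, assume that $\alpha\notin\partial\M$. As $c$ runs through a sequence of distinct PCF parameters different from $\alpha$, the average of $\log|\sigma(c)-\alpha|_v$ over the $k$-embeddings $\sigma:k(c)\to\C_v$ tends to $G_v(\alpha)$.
\end{theorem}

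For a place $v$ of a number field $K$, write $\delta_v=[K_v:\Q_v]/[K:\Q]$.

\begin{theorem}[Roth; see {\cite[Chapter 6]{BG}}]\label{roth}
Let $S'$ be a finite set of places of $K$, let $\mathcal{B}\subset K$ be finite, and let $\epsilon>0$. For all $y\in K\setminus\mathcal{B}$,
$$\sum_{v\in S'}\delta_v\Big(\log^+|y|_v+\sum_{\beta\in\mathcal{B}}\log^+\frac{1}{|y-\beta|_v}\Big)\leq(2+\epsilon)h(y)+O(1).$$
\end{theorem}

The next statement is a special case of \cite[Theorem E]{Sil}. That theorem applies because, for $\alpha\neq0$, the map $f_\alpha^2$ has no totally ramified fixed point other than $\infty$.

\begin{theorem}[Silverman]\label{silverman}
Let $\alpha,\beta\in K$, where $\alpha$ is not PCF, and let $v$ be a place of $K$. Then $\log^+(1/|a_j(\alpha)-\beta|_v)=o(p^j)$ as $j\to\infty$.
\end{theorem}

Next we need some potential theory. Let $E$ be $\M$, or $\mathcal{K}_c$ for some $c\in\M$. Let $\mu$ be its equilibrium measure, and $G(z)=\int\log|z-y|\,d\mu(y)$ its Green's function. The normalized Riemann map $\Psi$ from $\{|w|>1\}$ to $\C\setminus E$ satisfies L\"owner's inequality $|\Psi'(w)|\geq1-|w|^{-2}$ (see \cite{Pom}). So a path from a point with $G=\log R$ to $E$ has length at least $R+R^{-1}-2\geq(\log R)^2$. Therefore
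\begin{equation}\label{holder}
0\leq G(z)\leq\operatorname{dist}(z,E)^{1/2}.
\end{equation}

\begin{lemma}\label{energy}
Let $w\in E$, and let $y_1,\dots,y_N\in E$ be distinct, where $N\geq2$. Put
$$\mathcal{E}=6N\log N-\sum_{i\neq j}\log|y_i-y_j|,\qquad U=\sum_i\log\max(|y_i-w|,N^{-2}),$$
and $Y=\sum_i\log^+(N^{-2}/|y_i-w|)$, so that $\sum_i\log|y_i-w|=U-Y$.
\begin{itemize}
\item[(a)] We have $\mathcal{E}\geq0$ and $|U|\leq3+2\sqrt{\mathcal{E}\log N}$.
\item[(b)] If $\tau\geq2\log N$ and $|y_i-w|\geq e^{-\tau}$ for all $i$, then $Y\leq U+\sqrt{(\mathcal{E}+Y)(\tau+2)}$.
\end{itemize}
\end{lemma}
\begin{proof}
The form $\langle\eta,\eta'\rangle=-\iint\log|z-y|\,d\eta(z)\,d\eta'(y)$ is positive semidefinite on compactly supported signed measures of finite energy and total mass zero. Choose radii $r_i,r\leq N^{-2}$. Let $\mu_i$ and $\omega$ be the uniform probability measures on the circles $|z-y_i|=r_i$ and $|z-w|=r$. Put $\eta=\sum_i(\mu_i-\mu)$ and $\eta'=\omega-\mu$.

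By \eqref{holder}, we have $G\leq1/N$ on all these circles. Also $\langle\mu,\mu\rangle=0$, and $\langle\mu_i,\mu_j\rangle\leq-\log|y_i-y_j|$ for $i\neq j$ by subharmonicity. Hence
\begin{align*}
\langle\eta,\eta\rangle&\leq-\sum_{i\neq j}\log|y_i-y_j|+\sum_i\log(1/r_i)+2N,\\
\langle\eta',\eta'\rangle&\leq\log(1/r)+2/N,\\
\langle\eta,\eta'\rangle&=\theta-\sum_i\int\log\max(|z-w|,r)\,d\mu_i(z),\qquad\text{where }0\leq\theta\leq2.
\end{align*}

For (a), take $r_i=N^{-3}$ and $r=N^{-2}$. Then $\langle\eta,\eta\rangle\leq\mathcal{E}$ and $\langle\eta',\eta'\rangle\leq4\log N$. The last integrand is $N^2$-Lipschitz, so $|\langle\eta,\eta'\rangle+U|\leq3$. Now apply the Cauchy--Schwarz inequality.

For (b), take $r_i=\frac12\min(N^{-2},|y_i-w|)$ and $r=\frac12e^{-\tau}$. Then $\langle\eta,\eta\rangle\leq\mathcal{E}+Y$ and $\langle\eta',\eta'\rangle\leq\tau+2$. Since $r_i+r\leq|y_i-w|$, the $i$th integral equals $\log|y_i-w|$. Thus $\langle\eta,\eta'\rangle\geq Y-U$, and we apply Cauchy--Schwarz again.
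\end{proof}

\begin{lemma}\label{disc}
If $c_0\in\C$ is a Gleason parameter of period $n$, then $\operatorname{dist}(c_0,\partial\M)\geq C_0^{-2n}$.
\end{lemma}
\begin{proof}
Put $\epsilon=C_0^{-n}$, and let $|c-c_0|\leq\epsilon^2$. If $|x|\leq\epsilon$, then $|f_c(x)-c_0|\leq2\epsilon^2$. Since $f_{c_0}^{n-1}(c_0)=0$, \eqref{lip} gives $|f_c^n(x)|\leq2\epsilon^2C_0^{n-1}\leq\epsilon$. So the orbit of $0$ is bounded, and $c\in\M$.
\end{proof}

For the rest of the section, fix $k$, $S$ and $\alpha$ as in Conjecture \ref{conj}; implied constants may depend on them. Let $K$ be generated over $k$ by $\alpha$ and the $p$th roots of unity. Let $S'$ consist of the places of $K$ that lie above $S$ or satisfy $|\alpha|_v>1$. Since $\alpha$ is not PCF, the canonical height $\hat h=\sum_{v\in S'}\delta_vG_v(\alpha)$ of $\alpha$ under $f_\alpha$ is positive, and
\begin{equation}\label{height}
h(a_j(\alpha))=p^{j-1}\hat h+O(1).
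\end{equation}

\begin{proposition}\label{reduction}
Suppose that $c_0$ runs through an infinite sequence of distinct PCF parameters that are $S$-integral relative to $\alpha$. Let $(m,n)$ be the type of $c_0$, and $D=[k(c_0):k]$. Then $\min(m,n)\to\infty$, and
\begin{equation}\label{prox}
(\hat h+o(1))D\leq\Pi:=\sum_{\substack{\zeta^p=1\\ \zeta\neq1}}\ \sum_{v\in S'}\delta_v\log^+\frac{1}{|a_{m+n-1}(\alpha)-\zeta a_{m-1}(\alpha)|_v}.
\end{equation}
\end{proposition}
\begin{proof}
There are finitely many parameters of each type, so $m+n\to\infty$. By Northcott's theorem, $D\to\infty$. Let $H$ be the minimal polynomial of $c_0$ over $k$. Then $H(\alpha)\neq0$, and $|H(\alpha)|_v=1$ for $v\notin S'$. So the product formula gives $\sum_{v\in S'}\delta_v\log|H(\alpha)|_v=0$.

Let $S_\partial$ be the set of archimedean places of $K$ at which $\alpha\in\partial\M$. For $v\in S'\setminus S_\partial$, Theorem \ref{BIlocal} gives $\log|H(\alpha)|_v=DG_v(\alpha)+o(D)$.

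For $v\in S_\partial$ we have $G_v(\alpha)=0$. Apply Lemma \ref{energy} to $E=\M$, the point $w=\alpha$ and the roots of $H$, and write $\log|H(\alpha)|_v=U_v-Y_v$. The discriminant of $H$ is a nonzero integer of $k$. So the sum of $\mathcal{E}$ over the complex embeddings of $k$ is at most $6[k:\Q]D\log D$. Each term is nonnegative, so each is $O(D\log D)$. Thus $U_v\ll\sqrt D\log D$, and we obtain
\begin{equation}\label{Ysum}
\sum_{v\in S_\partial}\delta_vY_v=(\hat h+o(1))D.
\end{equation}

Suppose that $m=0$ infinitely often. By Lemma \ref{disc}, and since $D\leq p^n$, we may use Lemma \ref{energy}(b) with $\tau=2n\log C_0$. It gives $Y_v\ll\sqrt{nD\log D}+n$. By Theorem \ref{gle} we have $n\ll D^{2/3}$, so $Y_v=o(D)$. This contradicts \eqref{Ysum}.

We may therefore assume that $m\geq2$. Then $D\gg p^{m+n}$ by Theorem \ref{mis}(a). Every root of $H$ is a root of
$$F(c)=\prod_{\zeta^p=1,\ \zeta\neq1}\big(a_{m+n-1}(c)-\zeta a_{m-1}(c)\big).$$
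We have $\deg F\ll D$, and $|F|\leq4^p$ on $\M$. By the maximum principle, $\log|F|\leq p\log4+(\deg F)G$ on $\C$. For $v\in S_\partial$, it follows from \eqref{holder} that $\log|F|\leq O(1)$ on the circle $|c-\alpha|=D^{-2}$. Jensen's formula now gives $Y_v\leq O(1)-\log|F(\alpha)|_v$. Together with \eqref{Ysum}, this proves \eqref{prox}.

If $m$ is constant along a subsequence, then Theorem \ref{silverman} with $\beta=\zeta a_{m-1}(\alpha)$ gives $\Pi=o(p^{m+n})$. If $n$ is constant along a subsequence, we write
$$a_{m+n-1}(\alpha)-\zeta a_{m-1}(\alpha)=\prod_\beta\big(a_{m-1}(\alpha)-\beta\big),$$
where $\beta$ runs over the roots of $f_\alpha^n(x)-\zeta x$. Theorem \ref{silverman}, applied over a splitting field, again gives $\Pi=o(p^{m+n})$. Both cases contradict \eqref{prox}, so $\min(m,n)\to\infty$.
\end{proof}

The main theorem now follows from Roth's theorem.

\begin{proof}[Proof of Theorem \ref{main}]
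Suppose that there is a sequence as in Proposition \ref{reduction}. Put $N=p^{m+n-2}$ and
$$y=a_{m+n-1}(\alpha)/a_{m-1}(\alpha).$$
Since $\alpha$ is not PCF, $y$ is defined and $y^p\neq1$. Since $n\to\infty$, \eqref{height} gives $h(a_{m-1}(\alpha))=o(N)$ and $h(y)=(\hat h+o(1))N$. The number $a_{m+n-1}(\alpha)$ is integral outside $S'$, so
$$\sum_{v\in S'}\delta_v\log^+|y|_v\geq h(a_{m+n-1}(\alpha))-h(a_{m-1}(\alpha))=(\hat h+o(1))N.$$
We apply Theorem \ref{roth} with $\mathcal{B}$ the set of primitive $p$th roots of unity, and get
$$\Pi\leq\sum_{\zeta\in\mathcal{B}}\sum_{v\in S'}\delta_v\log^+\frac1{|y-\zeta|_v}+(p-1)h(a_{m-1}(\alpha))\leq(\hat h+o(1))N.$$
By \eqref{prox}, we have $D\leq(1+o(1))N$. Since $(p-1)/e>1$, this contradicts Theorem \ref{mis}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{other}]
Part (a) is contained in Proposition \ref{reduction}. For (b), suppose that there is a sequence as in that proposition. Fix $s\geq1$. For a primitive $p$th root of unity $\zeta$, consider the projective plane curve with affine equation $f_\alpha^s(X_1)=\zeta f_\alpha^s(X_2)$. It has $p^s$ distinct points at infinity, so it is smooth there. An affine singular point would give $a_i(\alpha)=\zeta a_j(\alpha)$ for some $1\leq i,j\leq s$, and then $\alpha$ would be PCF. So the curve is smooth.

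Let $P=(a_{m+n-1-s}(\alpha),a_{m-1-s}(\alpha))$. The heights of both coordinates tend to infinity, and so does their ratio. On an irreducible curve that is not a horizontal or vertical line, the heights of the two coordinates are comparable. Hence $P$ eventually avoids any given proper closed subset. By (V) and \eqref{height},
$$\Pi\leq4(p-1)h(P)+O_s(1)\leq8\hat h\,p^{m+n-1-s}+O_s(1).$$
For large $s$, this contradicts \eqref{prox} and Theorem \ref{mis}(a).
\end{proof}

\section{Proof of Theorem \ref{mis}}

We will build a nonzero determinant from Taylor expansions along the curve $f_c^n(x)=x$, and bound it at every place. Two known results are needed.

\begin{theorem}[Goksel \cite{G1}; see also {\cite[Theorem 2.1]{G2}}]\label{goksel}
Let $c_0$ be a Misiurewicz parameter of type $(m,n)$. Put $M_{m,n}=(p-1)p^{m-1}$ if $n\nmid m-1$, and $M_{m,n}=(p-1)(p^{m-1}-1)$ otherwise. Then $(a_n(c_0))^{M_{m,n}}=(p)$ in the ring of integers of $\Q(c_0)$. In particular, every prime above $p$ has ramification index at least $M_{m,n}$.
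\end{theorem}

The dynatomic polynomials $\Phi_n\in\Z[x,c]$ are defined by $f_c^n(x)-x=\prod_{j\mid n}\Phi_j(x,c)$. The polynomial $\Phi_n$ is monic in $x$, of degree $\nu=\nu(n)=(1+o(1))p^n$.

\begin{theorem}[\cite{Bousch,LS,Morton}]\label{dynatomic}
The polynomial $\Phi_n$ is irreducible in $\C[x,c]$.
\end{theorem}

We first work at the prime $p$. Put $\rho=p^{1/(p-1)}$, and let $r$ be a rational power of $p$ with $1<r<\rho$. Let $\mathcal{A}_r$ be the ring of power series $\sum u_it^i$ over $\C_p$ that converge on $|t|\leq r$. It is complete for the multiplicative norm $\|\sum u_it^i\|_r=\max|u_i|r^i$.

\begin{lemma}\label{branch}
Let $c_0\in\overline{\Q}_p$ be a PCF parameter of type $(m,n)$, where $m\geq0$. Let $t_0$ satisfy $t_0-t_0^p=c_0$, and let $j\in\Z/n\Z$. Then the residue $\bar t_0$ has degree $n$ over $\mathbb{F}_p$. Moreover, with $c(t)=t-t^p$, there is $x(t)\in\mathcal{A}_r$ with the following properties.
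\begin{itemize}
\item[(a)] We have $f_{c(t)}^n(x(t))=x(t)$, and $\|f_{c(t)}^i(x(t))\|_r\leq r$ for all $i\geq0$.
\item[(b)] If $\gamma\in\Gal(\overline{\Q}_p/\Q_p)$ sends $\bar t_0$ to $\bar t_0^{\,p^i}$, then $(x(\gamma t_0),c(\gamma t_0))=z_{j-i}(\gamma c_0)$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $f_{c(t)}(t+y)=t+g_t(y)$, where $g_t(y)=(t+y)^p-t^p$. Put $\eta=r^{p-1}/p<1$. For $y,y'$ in the unit ball of $\mathcal{A}_r$, the binomial theorem gives
\begin{equation}\label{contract}
\|g_t(y)-y^p\|_r\leq\eta,\qquad\|g_t(y)-g_t(y')\|_r\leq\max\big(\eta,\|y-y'\|_r^{p-1}\big)\|y-y'\|_r.
\end{equation}
The same inequalities hold for numbers $t,y,y'$ in the unit disc of $\C_p$. Hence, for $|t|\leq1$, the map $g_t^n$ has at most one fixed point in each residue class of that disc.

Note that $|t_0|\leq1$. The points $y_i=x_i(c_0)-t_0$ form a cycle of $g_{t_0}$ of length $n$. So their residues are distinct, and $\bar y_{i+1}=\bar y_i^{\,p}$. For $i\geq m$ we have $y_i=g_{t_0}^i(-t_0)$. Since Frobenius is injective, it follows that $\bar y_0=-\bar t_0$. Thus $\bar t_0$ has degree $n$.

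Let $u$ be the Teichm\"uller lift of $\bar y_j$, so that $u^{p^n}=u$. By \eqref{contract}, the map $g_t^n$ sends the ball $\|y-u\|_r\leq\eta$ into itself and is a contraction there. Let $y(t)$ be its fixed point, and put $x(t)=t+y(t)$. Then (a) holds. In (b), both $y(\gamma t_0)$ and $\gamma y_{j-i}$ are fixed points of $g_{\gamma t_0}^n$ with residue $\bar y_j$. So they are equal.
\end{proof}

\begin{lemma}\label{schwarz}
Suppose that $F\in\mathcal{A}_r$ has at least $q$ zeros in the disc $|t|\leq1$, counted with multiplicity. Then every Taylor coefficient of $F$, at every point of that disc, has absolute value at most $r^{-q}\|F\|_r$.
\end{lemma}
\begin{proof}
Write $F=F_1\prod_{i=1}^q(t-t_i)$ with $|t_i|\leq1$. Then $\|F\|_1=\|F_1\|_1\leq\|F_1\|_r=r^{-q}\|F\|_r$.
\end{proof}

For the rest of the section, $c_0$ is a Misiurewicz parameter of type $(m,n)$ with $n\geq2$. The points $x_j=x_j(c_0)$ are distinct nonzero algebraic integers. Put $\lambda_j=px_j^{p-1}$, and let $\lambda=\lambda(c_0)=\prod_j\lambda_j$ be the multiplier of the cycle. Then $\lambda-1$ is a unit at all places above $p$; in particular $\lambda\neq1$. So the curve $f_c^n(x)=x$ is smooth at $z=z_j(c_0)$, with local coordinate $c-c_0$, and near $z$ it coincides with $\Phi_n=0$.

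For a polynomial $P(x,c)$, let $\psi_{z,i}(P)$ be the coefficient of $(c-c_0)^i$ in the expansion of $P$ along the curve at $z$. Orders of vanishing at $z$ are always measured along the curve. We also write
\begin{equation}\label{local}
F(X,Y)=f_{c_0+Y}^n(x_j+X)-(x_j+X)=uX+wY+\cdots,\qquad u=\lambda-1.
\end{equation}

\begin{lemma}\label{finite}
Embed $\overline{\Q}$ in $\C_\ell$, where $\ell$ is a prime. If $P\in\C_\ell[x,c]$ has integral coefficients and vanishes to order at least $i$ at $z$, then $|(\lambda-1)^i\psi_{z,i}(P)|\leq1$.
\end{lemma}
\begin{proof}
Let $\beta$ be one of $u,w$ with the largest absolute value. The polynomial $\beta^{-2}F(\beta X,\beta Y)$ has integral coefficients, and one of its linear coefficients is $1$. By the formal implicit function theorem, its zero set at the origin is parametrized by integral power series in $\tau$ with tangent vector $(-w/\beta,u/\beta)$. Scaling back, we parametrize the curve at $z$ by integral power series with $c(\tau)=c_0+u\tau+\cdots$. The coefficient of $\tau^i$ in $P(x(\tau),c(\tau))$ is integral, and it equals $u^i\psi_{z,i}(P)$.
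\end{proof}

Now regard $c_0$ as a complex number. An \emph{arc} is a set of consecutive elements of $\Z/n\Z$, possibly empty or full. Let $\kappa\leq1$ be the minimum of $\prod_{j\in I}|\lambda_j|$ over all arcs $I$. For a large constant $C$ depending only on $p$, put
$$W(c_0)=\begin{cases}C^n&\text{if }|\lambda|<2,\\ Cn^2|\lambda|\kappa^{-2}&\text{if }|\lambda|\geq2.\end{cases}$$

\begin{lemma}\label{arch}
For each $j$, there is a holomorphic map $\tau\mapsto(x(\tau),c(\tau))$ from the unit disc to the curve $f_c^n(x)=x$ that sends $0$ to $z_j(c_0)$ and satisfies
$$|x(\tau)|\leq3,\qquad|c(\tau)-c_0|\leq n^{-2},\qquad|c'(0)|\geq|\lambda-1|/W(c_0).$$
\end{lemma}
\begin{proof}
Suppose first that $|\lambda|<2$. Put $\epsilon=C_0^{-n}/2$. By \eqref{lip}, the polynomial \eqref{local} is bounded by $1$ for $|X|,|Y|\leq\epsilon$. So its coefficients in total degree $i$ are bounded by $\epsilon^{-i}$. Choose $\beta$ as in the previous proof, and put $\sigma=\beta\epsilon^2/100$. Then $|\sigma|\leq\epsilon/100\leq n^{-2}$.

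The polynomial $F(\sigma X,\sigma Y)/(\beta\sigma)$ has linear part $(uX+wY)/\beta$, and its coefficients in total degree $i\geq2$ are bounded by $100^{1-i}$. One of the variables has linear coefficient $1$. By the contraction principle, we can solve for it as a holomorphic function of the other on the disc of radius $1/2$, with values in the unit disc. After scaling, we obtain the required map with $|c'(0)|=|u|\epsilon^2/200$.

Now suppose that $|\lambda|\geq2$. The points $x_j+\xi_j$ form a cycle of $f_{c_0+s}$ exactly when
$$\xi_{j+1}-\lambda_j\xi_j=s+R_j(\xi_j),\qquad\text{where }R_j(\xi)=(x_j+\xi)^p-x_j^p-\lambda_j\xi.$$
There is $C_1\geq1$, depending only on $p$, with $|R_j'(\xi)|\leq C_1|\xi|$ for $|\xi|\leq1$. The linear system $\xi_{j+1}-\lambda_j\xi_j=\eta_j$ has the solution
$$\xi_j=\frac{\lambda}{1-\lambda}\sum_{i=0}^{n-1}\frac{\eta_{j+i}}{\lambda_j\cdots\lambda_{j+i}}.$$
So its solution operator has norm at most $\Lambda=2n/\kappa$ for the sup norm. Compose this operator with $\xi\mapsto(s+R_j(\xi_j))_j$. For $|s|\leq1/(4C_1\Lambda^2)$, the result is a contraction of the ball $\|\xi\|\leq1/(2C_1\Lambda)$ into itself. Its fixed point is holomorphic in $s$, and we take $c(\tau)=c_0+\tau/(4C_1\Lambda^2)$.
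\end{proof}

The number $W$ may be large at some conjugates of $c_0$, but its average is under control.

\begin{proposition}\label{average}
The average of $\log W$ over the conjugates of $c_0$ over $\Q$ is at most
$$A=n\log p+O(n^{3/4}\log n),$$
uniformly in $m$.
\end{proposition}
\begin{proof}
Put $B=\lceil\sqrt n\rceil$, and partition $\Z/n\Z$ into arcs, called blocks, with between $B$ and $2B$ elements each. For a block $I$ and a complex embedding of $\Q(c_0)$, put $s_I=\sum_{j\in I}\log|x_j|$. Let $\Theta=\sum_I|s_I|$.

Apply Lemma \ref{energy}(a) to $E=\mathcal{K}_{c_0}$, the point $w=0$ and the points $x_j$ with $j\in I$. It gives $\max(s_I,0)\leq3+2\sqrt{\mathcal{E}\log|I|}$. The differences $x_i-x_j$ are nonzero algebraic integers, so the average of $\mathcal{E}$ over the embeddings is at most $6|I|\log|I|$. By concavity, the average of $\max(s_I,0)$ is $O(\sqrt B\log B)$. The $x_j$ are nonzero algebraic integers too, so the average of $s_I$ is nonnegative. Hence $|s_I|$ has average $O(\sqrt B\log B)$, and $\Theta$ has average $O(n^{3/4}\log n)$.

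In each embedding we have $\big|\log|\lambda|-n\log p\big|\leq(p-1)\Theta$. An arc consists of whole blocks and parts of at most two blocks. Since $|x_j|\leq2$, this gives $\log(1/\kappa)\leq(p-1)(\Theta+4B\log2)$. Finally, if $|\lambda|<2$, then $n\ll\Theta$. In both cases, therefore, $\log W\leq n\log p+O(\Theta+\sqrt n)$.
\end{proof}

We can now put the local estimates together.

\begin{proof}[Proof of Theorem \ref{mis}]
Let $D=[k(c_0):k]$, and assume that $n\geq2$. Let $\mathfrak{f}$ be the least common multiple of the residue degrees of $p$ in $k$, and put $n'=n/\gcd(n,\mathfrak{f})$. The set
$$Z=\{z_j(c): c\text{ is a $k$-conjugate of }c_0,\ j\in\mathfrak{f}\cdot(\Z/n\Z)\}$$
has $n'D$ elements. Let $L$ be a large integer. Until we let $L\to\infty$, implied constants may depend on $c_0$ and $k$.

Let $V$ be the $\overline{\Q}$-span of the monomials $x^ac^b$ with $a<\nu$ and $b<L$. By Theorem \ref{dynatomic}, no nonzero element of $V$ is killed by all the functionals $\psi_{z,i}$ with $z\in Z$ and $i\geq0$. List these functionals in order of increasing $i$, and keep each one that is linearly independent of its predecessors on $V$. We obtain $\psi_1,\dots,\psi_{\nu L}$. Let $i_s$ be the order of $\psi_s$, and $c_s$ the second coordinate of its base point. By construction:
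\begin{itemize}
\item[$(*)$] If $P\in V$ is killed by $\psi_1,\dots,\psi_{s-1}$, then $P$ vanishes to order at least $i_s$ at every point of $Z$.
\end{itemize}
Each order occurs at most $n'D$ times, so
\begin{equation}\label{J}
J:=\sum_si_s\geq\frac{(\nu L)^2}{2n'D}-\nu L.
\end{equation}
Put $\psi_s^*=(\lambda(c_s)-1)^{i_s}\psi_s$, and consider the nonzero algebraic number
$$\Delta=\det\big(\psi_s^*(x^ac^b)\big).$$

We bound $\Delta$ in each embedding of $\overline{\Q}$ into $\C_\ell$ or $\C$, always in the same way. Choose a basis of $V$ over that field, and give $V$ the corresponding sup norm, or the Euclidean norm over $\C$. After an isometric change of basis, we have vectors $P_s$ of norm $1$ such that $P_s$ is killed by $\psi_1,\dots,\psi_{s-1}$. The determinant in the chosen basis then has absolute value $\prod_s|\psi_s^*(P_s)|$, and $(*)$ applies to each $P_s$.

\emph{Primes $\ell\neq p$.} We use the monomial basis. Lemma \ref{finite} gives $|\Delta|\leq1$.

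\emph{Complex embeddings.} We use the basis $x^aT_b(c,c)$, which has the same determinant. On $\M$ we have $\log|T_b(c,c)|\leq O(\log L)$. By the maximum principle and \eqref{holder}, it follows that $\log|P_s|\leq L/n+O(\log L)$ on the discs of Lemma \ref{arch}. On the disc through the base point of $\psi_s$, the coefficient of $\tau^{i_s}$ in $P_s$ is $c'(0)^{i_s}\psi_s(P_s)$. So Cauchy's inequality gives
$$\log|\Delta|\leq\frac{\nu L^2}{n}+\sum_si_s\log W(c_s)+O(L\log L).$$
By Proposition \ref{average}, the middle term has average at most $JA$ over the embeddings. We may assume that $A>0$.

\emph{The prime $p$.} We use the basis $\theta^{a+pb}x^ac^b$, where $\theta\in\C_p$ and $|\theta|=1/r$. Write the base point of $\psi_s$ as $z_j(c_s)$, and apply Lemma \ref{branch} to $c_s$ and $j$. The series $F_s(t)=P_s(x(t),c(t))$ satisfies $\|F_s\|_r\leq1$.

Let $k_1\subset\overline{\Q}_p$ be the compositum of the closure of $k$ with the unramified extension of $\Q_p$ of degree $\mathfrak{f}$. The extension $k_1(t_0)/k_1$ has residue degree at least $n'$ by Lemma \ref{branch}. It has ramification index at least $M_{m,n}/e$ by Theorem \ref{goksel}, because it contains $c_s$. So $t_0$ has at least $n'M_{m,n}/e$ conjugates over $k_1$. By Lemma \ref{branch}(b), the map $(x(t),c(t))$ sends each of them to a point of $Z$. By $(*)$, the series $F_s$ vanishes to order at least $i_s$ at each of them.

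Since $c'(t_0)=1-pt_0^{p-1}$ and $\lambda(c_s)-1$ are units, the coefficient of $(t-t_0)^{i_s}$ in $F_s$ has the same absolute value as $\psi_s^*(P_s)$. Lemma \ref{schwarz} now gives $|\psi_s^*(P_s)|\leq r^{-i_sn'M_{m,n}/e}$. Also $\sum_{a,b}(a+pb)=p\nu L^2/2+O(L)$. Undoing the scaling and letting $r\to\rho$, we get
$$\log|\Delta|\leq\Big(\frac{p\nu L^2}{2}-\frac{n'M_{m,n}}{e}J\Big)\log\rho+O(L).$$

The product formula for $\Delta$ therefore yields
$$J\Big(\frac{n'M_{m,n}}{e}\log\rho-A\Big)\leq\Big(\frac p2\log\rho+\frac1n\Big)\nu L^2+O(L\log L).$$
If the bracket on the left is positive, we insert \eqref{J} and let $L\to\infty$. This gives
$$D\Big(p\log\rho+\frac2n\Big)\geq\nu\Big(\frac{M_{m,n}}{e}\log\rho-\frac{A}{n'}\Big),$$
and the same inequality is trivial if the bracket is not positive. Now $n'\geq n/\mathfrak{f}$ and $\log p=(p-1)\log\rho$. Hence, as $n\to\infty$ and uniformly in $m$,
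\begin{equation}\label{final}
D\geq(1+o(1))\,p^{n-1}\Big(\frac{M_{m,n}}{e}-\mathfrak{f}(p-1)-o(1)\Big).
\end{equation}

Letting $m\to\infty$ as well proves (b). For (a), take $k=\Q$, so that $e=\mathfrak{f}=1$. If $n\geq2$, then $n\mid m-1$ forces $m\geq3$, and in either case $M_{m,n}-(p-1)\geq p^{m-1}/2$. So \eqref{final} proves (a) for large $n$. For bounded $n$, including $n=1$, Theorem \ref{goksel} gives $D\geq M_{m,n}\gg p^{m+n}$.
\end{proof}

\section{Proof of Theorem \ref{gle}}

For a Gleason parameter there is no ramification to use, and the estimates of Section 3 are too weak. Instead, we construct a polynomial that vanishes on the whole cycle, and then study its roots over $\Q(c)$.

Let $c_0$ be a Gleason parameter of period $n$, and write $z_j=z_j(c_0)$ and $D=[\Q(c_0):\Q]$. Throughout this section we assume, for a contradiction, that $n$ is large and $D<n^{3/2}$. Put $q=\lceil\log^2n\rceil$, and let $X=p^g$ be the smallest power of $p$ with $X\geq2qD$. Then
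\begin{equation}\label{sizes}
X\ll D\log^2n,\qquad g\ll\log n.
\end{equation}

\begin{lemma}\label{aux}
There is a nonzero polynomial $P=\sum_{b<X}u_bT_b(x,c)$, with $u_b\in\Z$, such that $P(z_j)=0$ for all $j\in\Z/n\Z$.
\end{lemma}
\begin{proof}
Put $B=2X\cdot2^{pg}$, so that $\log B\ll\log n$. If all $|u_b|\leq B$, then each $P(z_j)$ is an integer of $\Q(c_0)$ whose conjugates are bounded by $B^2/2$. So it vanishes if it is divisible by $B^2$. There are $(B+1)^X$ choices of coefficients with $0\leq u_b\leq B$. There are at most $B^{2qD}\leq B^X$ possibilities for $(P(z_1),\dots,P(z_q))$ modulo $B^2$. Taking a difference, we find $P\neq0$ with $|u_b|\leq B$ that vanishes at $z_1,\dots,z_q$.

Fix $j$ and an embedding of $\overline{\Q}$ into $\C_p$, and apply Lemma \ref{branch} with $r=\sqrt\rho$. By part (a), the series $P(x(t),c(t))$ has norm at most $r^{pg}$. Let $\gamma$ be a lift of Frobenius. The points $\gamma^it_0$, for $0\leq i<n$, are distinct. By part (b), the value of the series at $\gamma^it_0$ is $\gamma^i(P(z_{j-i}))$. So the series has at least $q$ zeros in the unit disc, and Lemma \ref{schwarz} gives $|P(z_j)|\leq r^{pg-q}$.

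This holds in every $p$-adic embedding. If $P(z_j)\neq0$, the product formula gives $B^2r^{pg-q}\geq1$, which is false for large $n$.
\end{proof}

The leading coefficient of $P$ in $x$ is a constant. So the roots of $P$ in $\overline{\Q(c)}$ are integral over $\Q[c]$, and its monic irreducible factors lie in $\Q[c][x]$. Write $f=f_c$. Extend the valuation $-\deg$ from $\Q(c)$ to $\overline{\Q(c)}$, and put
$$\mathcal{G}(\xi)=\lim_{j\to\infty}p^{-j}\max(0,\deg f^j(\xi)).$$
If $\deg\xi>1/p$, then $\deg f(\xi)=p\deg\xi$. It follows that the limit exists, that $\mathcal{G}(f(\xi))=p\,\mathcal{G}(\xi)$, and that $\mathcal{G}(\xi)=\deg\xi$ whenever $\deg\xi>1/p$. In particular $\deg\xi\leq1/p+\mathcal{G}(\xi)$ for all $\xi$, and \eqref{basis} gives
\begin{equation}\label{degP}
\deg P(\xi)\leq g+X\mathcal{G}(\xi).
\end{equation}

\begin{lemma}\label{mahler}
The sum of $\mathcal{G}(\xi)$ over the roots $\xi$ of $P$ is at most $g$.
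\end{lemma}
\begin{proof}
Up to a nonzero constant factor, and with roots counted with multiplicity,
$$\prod_{P(\xi)=0}\big(f^j(\xi)-c\big)=\prod_{f^j(\eta)=c}P(\eta).$$
For large $j$, a factor on the left has degree $1$ if $\mathcal{G}(\xi)=0$, and degree $p^j\mathcal{G}(\xi)$ otherwise. On the right we have $\mathcal{G}(\eta)=p^{-j}$, so the total degree is at most $p^jg+X$ by \eqref{degP}. Divide by $p^j$ and let $j\to\infty$.
\end{proof}

Let $Q\in\Q[c][x]$ be monic and irreducible, with a root $\xi$, and let $Q^+$ be the minimal polynomial of $f(\xi)$ over $\Q(c)$. Then $Q$ divides $Q^+(f(x))$, so $Q(z_j)=0$ implies $Q^+(z_{j+1})=0$.

\begin{lemma}\label{chain}
There are distinct monic irreducible factors $Q_0,\dots,Q_l$ of $P$ with $Q_{i+1}=Q_i^+$, where $n/\log^3n\ll l\leq n$.
\end{lemma}
\begin{proof}
Let $R$ be the product of the distinct monic irreducible factors $Q$ of $P$ for which $Q^+\nmid P$. Then $R$ is coprime to $P(f(x))$, so their resultant in $x$ is a nonzero element of $\Q[c]$. By \eqref{degP} and Lemma \ref{mahler}, its degree is
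$$\sum_{R(\xi)=0}\deg P(f(\xi))\leq Xg+pXg.$$
Let $I$ be the set of $j\in\Z/n\Z$ with $R(z_j)=0$. The resultant is the determinant of multiplication by $P(f(x))$ on $\Q[c][x]/(R)$. At $c=c_0$, the two polynomials have the distinct common roots $x_j(c_0)$, $j\in I$. So the matrix has corank at least $|I|$ there, and the resultant vanishes to order at least $|I|$ at each of the $D$ conjugates of $c_0$. By \eqref{sizes},
$$|I|\leq(p+1)Xg/D\ll\log^3n.$$

Hence there are $l\gg n/\log^3n$ consecutive indices $j_0,\dots,j_0+l-1$ outside $I$, with $l\leq n$. Choose a monic irreducible factor $Q_0$ of $P$ that vanishes at $z_{j_0}$, and put $Q_{i+1}=Q_i^+$. By induction, $Q_i$ divides $P$ and vanishes at $z_{j_0+i}$ for $0\leq i\leq l$.

Suppose that $Q_i=Q_{i'}$ with $i<i'$. Then $f^{i'-i}$ maps the set of roots of $Q_i$ into itself, so one of these roots is periodic. By Theorem \ref{dynatomic}, we have $Q_i=\Phi_{n_1}$ for some $n_1$. Since $Q_i$ vanishes at a point of exact period $n$, we have $n\mid n_1$. Then $X>\deg_xQ_i\gg p^n$, which contradicts \eqref{sizes}.
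\end{proof}

It remains to show that such a long chain cannot exist.

\begin{proof}[Proof of Theorem \ref{gle}]
Let $\xi_0$ be a root of $Q_0$, and put $\xi_i=f^i(\xi_0)$. The $Q_i$ are distinct factors of $P$, so their degrees in $x$ sum to less than $X$. Hence, for some $i_0\leq l/3$, the field $\mathcal{F}=\Q(c)(\xi_{i_0})$ has degree at most $3X/l$ over $\Q(c)$. It contains $\xi_i$ for all $i\geq i_0$.

Every conjugate of $\xi_l$ is a root of $P$, and so satisfies $\mathcal{G}\leq g$ by Lemma \ref{mahler}. For $i\leq2l/3$, every conjugate of $\xi_i$ therefore satisfies $\mathcal{G}\leq gp^{-l/3}<1/p$. It follows that
\begin{equation}\label{small}
\deg\xi\leq1/p\quad\text{for every conjugate $\xi$ of $\xi_i$, if }i\leq2l/3.
\end{equation}

Suppose that $\xi$ and $f(\xi)$ have degree at most $1/p$. We have $f(\xi)=\prod(\xi-s)$, where $s$ runs over the $p$th roots of $-c$. So exactly one of these roots satisfies $\deg(\xi-s)<1/p$; call it the symbol of $\xi$. If $\xi$ and $\xi'$ have the same symbol, then
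$$\deg\big(f(\xi)-f(\xi')\big)=\deg(\xi-\xi')+(p-1)/p.$$
The elements $\xi_i$ with $l/3\leq i\leq l/2$ are distinct. Choose $N\geq l/(7p^2)$ of them, say $\eta_1,\dots,\eta_N$, that have a common symbol and whose images under $f$ have a common symbol. Applying the last formula twice and using \eqref{small}, we get
$$\deg(\eta_i-\eta_j)\leq\frac1p-\frac{2(p-1)}p\leq-\frac1p.$$

The Vandermonde determinant $\Delta=\prod_{i<j}(\eta_j-\eta_i)\in\mathcal{F}$ thus has degree at most $-N(N-1)/(2p)$. On the other hand, $\Delta=\det(T_b(\eta_j,c))_{0\leq b<N,\,1\leq j\leq N}$. The entries involve only the iterates $f^s(\eta_j)$ with $s\leq\log_pN\leq l/6$. So, by \eqref{small}, every conjugate of $\Delta$ has degree at most $N(1+\log_pN)$. The norm of $\Delta$ from $\mathcal{F}$ to $\Q(c)$ is a nonzero polynomial, so its degree is nonnegative. Therefore
$$\frac{N(N-1)}{2p}\leq\frac{3X}{l}\,N(1+\log_pN),$$
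and $l^2\ll X\log n$. By Lemma \ref{chain} and \eqref{sizes}, this gives $D\gg n^2/\log^9n$. For large $n$, this contradicts the assumption $D<n^{3/2}$.
\end{proof}

\end{document}
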